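\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\dbar}
\newcommand{\e}{\varepsilon}
\newcommand{\bC}{\mathbb{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[K\"ahler--Einstein metrics and obstruction flatness]{K\"ahler--Einstein metrics and obstruction flatness without constant Ricci eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(L,h)$ be a negative line bundle inducing a K\"ahler metric $g$ on its base $M$. When $g$ has constant Ricci eigenvalues, Ebenfelt, Xiao and Xu proved that the circle bundle is obstruction flat, and that the disk bundle carries a complete K\"ahler--Einstein metric if $g$ is complete and the eigenvalues are less than one. We show that for the second conclusion the eigenvalues need only stay in a compact subset of $(-\infty,1)$. More generally, every complete K\"ahler manifold with Ricci curvature between two negative constants carries a complete K\"ahler--Einstein metric. Both statements fail without the lower bound, which answers a question of the same authors. Finally, we give a necessary and sufficient condition for obstruction flatness of the circle bundle in every dimension, and construct compact obstruction flat examples with nonconstant Ricci eigenvalues.
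\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\subset\bC^{n+1}$ be a smooth strongly pseudoconvex hypersurface. On its pseudoconvex side, a K\"ahler metric with potential $-\log u$ is Einstein if
\[
J(u):=u^{n+2}\det\bigl((-\log u)_{j\bar k}\bigr)=1 .
\]
When $\Sigma$ is the boundary of a bounded domain, Cheng and Yau \cite{CY} found a solution for which the metric is complete. This solution is usually not smooth up to $\Sigma$. By Fefferman \cite{Fe}, there is a smooth defining function with
\begin{equation}\label{fef}
J(u)=1+\mathcal O\,u^{n+2}.
\end{equation}
Up to a nonzero constant, $\mathcal O|_\Sigma$ is the coefficient of the first logarithmic term in the Lee--Melrose expansion \cite{LM} of the exact solution. Graham \cite{Gr} showed that it is a local CR invariant whose vanishing removes all logarithmic terms. It is called the \emph{obstruction function}, and $\Sigma$ is \emph{obstruction flat} if it vanishes identically.

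We study these notions for a negative Hermitian line bundle $\pi:(L,h)\to M$ over a connected complex manifold of dimension $n$. The curvature $\omega$ of the dual bundle defines a K\"ahler metric $g$ on $M$. We write
\[
D(L)=\{v\in L:|v|_h<1\},\qquad S(L)=\{v\in L:|v|_h=1\}.
\]
The \emph{Ricci eigenvalues} of $g$ are the eigenvalues of $\Ric\cdot g^{-1}$. Assuming that they are constant on $M$, Ebenfelt, Xiao and Xu \cite[Theorems 1.1 and 1.4]{EXX} reduced the equation $J(u)=1$ to an ODE and proved:
\begin{itemize}
\item[(A)] $S(L)$ is obstruction flat;
\item[(B)] if $g$ is complete and the eigenvalues are less than one, then $D(L)$ carries a complete K\"ahler--Einstein metric of negative Ricci curvature.
\end{itemize}
At the end of \cite[\S2.2]{EXX} they ask whether (B) holds for every complete $g$ with $\Ric<g$. Our first result replaces constancy by boundedness.

\begin{thm}\label{thm disk}
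Suppose that $g$ is complete and that $-\Lambda g\le\Ric(g)\le\lambda g$ for some constants $\Lambda$ and $\lambda<1$. Then $D(L)$ carries a unique complete K\"ahler--Einstein metric with Ricci curvature $-(n+2)$.
\end{thm}

There is no ODE in this generality. We deduce Theorem \ref{thm disk} from a result on arbitrary K\"ahler manifolds.

\begin{thm}\label{thm KE}
Let $(X,\omega)$ be a complete K\"ahler manifold whose Ricci curvature lies between two negative constants. Then $X$ carries a unique complete K\"ahler metric $\widetilde\omega$ with $\Ric(\widetilde\omega)=-\widetilde\omega$. The volume forms of $\omega$ and $\widetilde\omega$ are uniformly equivalent.
\end{thm}

\begin{rmk}
Cheng and Yau \cite{CY} proved Theorem \ref{thm KE} for manifolds of bounded geometry. The flow approach of Lott and Zhang \cite{LZ} requires bounded curvature. Its extension by Huang, Lee and Tam \cite{HLT} requires a lower bound on the bisectional curvature, and an exhaustion function with bounded gradient and complex Hessian. Wu and Yau \cite{WY} assume instead negatively pinched holomorphic sectional curvature. Theorem \ref{thm KE} involves only the Ricci tensor and allows collapsing. For compact $M$, Theorem \ref{thm disk} is known; see \cite{CY,vC,HCW}.
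\end{rmk}

The value $\lambda=1$ is not allowed in Theorem \ref{thm disk}, by the example of $\mathbb{CP}^n$ in \cite{EXX}. We show that the lower bound cannot be omitted either. Thus the question of \cite{EXX}, as posed, has a negative answer.

\begin{thm}\label{thm counter}
For every $n\ge3$ there is a negative line bundle over an $n$-dimensional manifold such that $g$ is complete and $\Ric(g)\le0$, but $D(L)$ carries no complete K\"ahler--Einstein metric. Nevertheless, $D(L)$ carries a complete K\"ahler metric with Ricci curvature at most $-1$.
\end{thm}

We next turn to (A). On any K\"ahler manifold $(M,\omega)$ of dimension $n$, define functions $a_0=1,a_1,\dots,a_{n+2}$ by the following identities of formal power series in $s$:
\begin{equation}\label{rec}
\begin{gathered}
v_s=\sum_{k=0}^{n+1}\frac{n+2}{n+2-k}\,a_ks^k,\qquad
\omega_s=\omega-s\Ric(\omega)+\ddb\int_0^s\log v_\sigma\,d\sigma,\\
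\frac{\omega_s^n}{\omega^n}=\sum_{k=0}^{n+2}a_ks^k+O(s^{n+3}).
\end{gathered}
\end{equation}
This is a recursion, since the coefficient of $s^k$ in $\omega_s^n$ involves only $a_0,\dots,a_{k-1}$.

\begin{thm}\label{thm obs}
The obstruction function of $S(L)$ equals $\pi^*a_{n+2}$ up to a nowhere vanishing factor. In particular, $S(L)$ is obstruction flat if and only if $a_{n+2}\equiv0$.
\end{thm}

\begin{rmk}
If the Ricci eigenvalues are constant, then by induction all $a_k$ are constant. Hence $\omega_s^n=(\omega-s\Ric(\omega))^n$ has degree at most $n$, and (A) follows. If $n=2$ and the scalar curvature is constant, put $C=\det(\Ric\cdot g^{-1})$. Then \eqref{rec} gives
\[
a_2=C,\qquad a_3=\tfrac23\Delta C,\qquad a_4=\tfrac23\bigl(\Delta^2C+R^{\alpha\bar\beta}C_{\alpha\bar\beta}\bigr),
\]
which recovers the criterion for surfaces in \cite{EXX}.
\end{rmk}

Accordingly, a K\"ahler metric is called obstruction flat if $a_{n+2}\equiv0$. Our last result shows that the converse of (A) fails even over compact manifolds.

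\begin{thm}\label{thm compact}
\begin{enumerate}
\item Let $(Y,\omega_Y)$ be a compact K\"ahler manifold with $\Ric(\omega_Y)=\omega_Y$ and without nonzero holomorphic vector fields. Then every K\"ahler class close to $[\omega_Y]$ contains an obstruction flat metric.
\item For every $n\ge2$ there is a negative line bundle over a compact $n$-dimensional manifold such that $S(L)$ is obstruction flat and $g$ does not have constant Ricci eigenvalues.
\end{enumerate}
\end{thm}

We do not settle the question of \cite{EXX} for $n\le2$, nor the borderline case in which $-\Lambda g\le \Ric(g)<g$ and the Ricci eigenvalues have supremum one.

Theorems \ref{thm disk} and \ref{thm KE} are proved in \S\ref{sec KE}, Theorem \ref{thm counter} in \S\ref{sec counter}, and Theorems \ref{thm obs} and \ref{thm compact} in \S\ref{sec obs}. The last section is independent of the other two.

\section{Proof of Theorems \ref{thm disk} and \ref{thm KE}}\label{sec KE}

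The usual second order estimate for the Monge--Amp\`ere equation needs a bound on the bisectional curvature, so we proceed differently. We solve a Dirichlet problem whose solution has Ricci curvature bounded below outside a thin layer (\S\ref{sec dir}). A barrier argument shows that this layer is far from any given point, as measured in the solution metric itself (\S\ref{sec dist}). Gradient estimates for pluricanonical sections then give interior estimates, and peak sections give completeness (\S\ref{sec end}).

Throughout, $X$ is connected and of dimension $m$. Uniqueness follows from Yau's Schwarz lemma \cite{Ya,CY}. By the Aubin--Yau theorem and uniformization, we may assume that $X$ is noncompact and $m\ge2$. After scaling,
\[
\omega\le\theta:=-\Ric(\omega)\le\Lambda\omega .
\]
The metric induced by $\omega$ on $K_X$ has curvature $\theta$. For a function $f$ and a section $\sigma$ of $K_X^N$ we put $\theta_f=\theta+\ddb f$ and $|\sigma|_f^2=|\sigma|^2e^{-Nf}$. The latter metric has curvature $N\theta_f$.

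\subsection{Holomorphic sections and exhaustion functions}\label{sec pre}

For a K\"ahler metric $\eta$ we write $\Delta=\Delta_\eta=\tr_\eta\ddb$, which is half the Riemannian Laplacian. We use three standard local estimates; see \cite{SC}, and \cite[\S2]{DS} for the Bochner formulas behind the third. Suppose that $B(x,4r)$ is relatively compact, that $\Ric(\eta)\ge-\Lambda\eta$ on it, and that $r\le R$. Let $a,b\geq0$ be constants.
\begin{itemize}
\item[(E1)] If $u\ge0$ and $\Delta u\ge-au-b$ weakly on $B(x,r)$, then
\[
\sup\nolimits_{B(x,r/2)}u\le C(m,\Lambda,R,a)\bigl(\avg_{B(x,r)}u+b\bigr).
\]
\item[(E2)] If $u\ge0$ and $\Delta u\le b$ on $B(x,4r)$, then $\avg_{B(x,r)}u\le C(m,\Lambda,R)(u(x)+b)$.
\item[(E3)] If $4r=1$ and $\sigma$ is a holomorphic section of a line bundle with curvature $N\eta$, then $|\nabla\sigma|(x)\le C(m,\Lambda,N)\sup_{B(x,1)}|\sigma|$.
\end{itemize}
None of these requires a lower volume bound.

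We also use the regularized minimum $\mu(t_1,\dots,t_k)$. It is the convolution of $\min_i t_i$, in each variable, with a fixed smooth even probability density supported in $[-\frac12,\frac12]$. It is smooth and concave, its partial derivatives $\mu_i$ are nonnegative with sum one, and $\min-\frac12\le\mu\le\min$. A variable with $t_i\ge1+\min_jt_j$ has $\mu_i=0$ and can be omitted.

Let $E$ be a Hermitian holomorphic line bundle and let $0<\delta\le1$. A \emph{$(q,\delta)$-peak at $y$} is a holomorphic section $e$ of $E^q$ over $B(y,\delta)$ such that $|e(y)|=1$, $|e|\le2$, and $|e|\le\frac12$ outside $B(y,\delta/2)$.

\begin{lemma}\label{lem sec}
Let $(Y,\eta)$ be a complete K\"ahler manifold of dimension $m$ with $\Ric(\eta)\ge-\Lambda\eta$, and let $E$ have curvature between $\eta$ and $\Lambda\eta$.
\begin{enumerate}
\item If there is a $(q,\delta)$-peak at $y$, then there is $\sigma_0\in H^0(Y,E^N)$ with $|\sigma_0(y)|\ge\frac12$ and $|\sigma_0|^2\le C\exp(-d(y,\cdot))$. Here $N\geq1$ and $C$ depend only on $m,\Lambda,q,\delta$.
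\item For every $y\in Y$, some positive power of $E$ has holomorphic sections $\sigma_0,\dots,\sigma_m$ which tend to zero at infinity, such that $\sigma_0(y)\ne0$ and the $\sigma_j/\sigma_0$ are local coordinates at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We combine H\"ormander's method with an estimate of Agmon type. Let $s$ be a smooth section of $E^N$ with compact support in $B(y,1)$. By completeness, the Bochner--Kodaira inequality
\[
(N-\Lambda)\|\alpha\|^2\le\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2
\]
holds for all $E^N$-valued $(0,1)$-forms in the domains of $\dbar$ and $\dbar^*$. For $N>\Lambda$ the Kodaira Laplacian $\Box$ is therefore invertible. The form $\alpha=\Box^{-1}\dbar s$ is $\dbar$-closed, and $u=\dbar^*\alpha$ solves $\dbar u=\dbar s$.

By the Bishop--Gromov inequality, there is $a=a(m,\Lambda)\geq1$ such that
\[
\Vol B(y,1)\le C\exp\bigl((2a-1)d(x,y)\bigr)\Vol B(x,1)\quad\text{for all }x.
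\]
Let $\kappa=\exp(a\min(d(y,\cdot),j))$, a bounded Lipschitz function. Applying the Bochner--Kodaira inequality to $\kappa\alpha$, and integrating by parts, we get
\begin{align*}
(N-\Lambda)\|\kappa\alpha\|^2&\le2\|\kappa u\|^2+Ca^2\|\kappa\alpha\|^2,\\
\|\kappa u\|^2=\langle\dbar(\kappa^2u),\alpha\rangle&\le\bigl(\|\kappa\dbar s\|+2a\|\kappa u\|\bigr)\|\kappa\alpha\|.
\end{align*}
For $N\ge N_0(m,\Lambda)$ these give $\|\kappa u\|\le\|\kappa\dbar s\|\le C\|\dbar s\|$. Let $j\to\infty$. The section $\sigma=s-u$ is holomorphic, so $\Delta|\sigma|^2\ge-Nm\Lambda|\sigma|^2$, and (E1) yields
\begin{equation}\label{decay}
|\sigma(x)|^2\le C(m,\Lambda,N)\exp(-d(x,y))\,\frac{\|s\|^2+\|\dbar s\|^2}{\Vol B(y,1)} .
\end{equation}

For (1), take $N=qk$ and $s=\chi e^k$. Here $e$ is the peak, and $\chi$ is a cutoff supported in $B(y,\delta)$, equal to one on $B(y,\delta/2)$, with $|\nabla\chi|\le4/\delta$. Then $\|s\|^2\le4^k\Vol B(y,1)$ and $\|\dbar s\|^2\le C4^{-k}\Vol B(y,1)$. The section $u$ is holomorphic on $B(y,\delta/2)$. For large $k$, (E1) in the metric $k\eta$ and the Bishop--Gromov inequality give $|u(y)|^2\le Ck^m4^{-k}$. Fix $k$ so that this is at most $\frac14$, and apply \eqref{decay}.

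For (2), choose coordinates $z$ centered at $y$ and a local frame of $E$ whose norm has a strict local maximum, equal to one, at $y$. A power $e$ of this frame is a peak on a small ball. Apply the construction to $s_0=\chi e^k$ and $s_j=\chi z_je^k$. On $B(y,k^{-1/2})$ the norm $|e|^k$ is bounded below, so the holomorphic functions $(\sigma_j-s_j)/e^k$ have exponentially small $L^2$ norms there. By Cauchy's estimates their $1$-jets at $y$ tend to zero. Hence $d(\sigma_j/\sigma_0)\to dz_j$ at $y$ as $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem exh}
There are smooth exhaustion functions $0\le\ell\le\rho$ on $X$ with
\[
\ddb\rho\le\theta,\qquad |\partial\ell|_\omega^2+|\Delta_\omega\ell|\le1 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem sec}(2), there are sections $\sigma_i\in H^0(X,K_X^{N_i})$, $i\ge1$, without common zeros, which tend to zero at infinity and satisfy $|\sigma_i|\le1$. Put $t_i=i-N_i^{-1}\log|\sigma_i|^2\geq i$. Then $\ddb t_i=\theta$ where $t_i$ is finite, and $\min_it_i$ is an exhaustion function. Locally, all but finitely many variables can be omitted from $\rho=\mu(t_1,t_2,\dots)$, and $t_i$ can be omitted near the zeros of $\sigma_i$. So $\rho$ is a smooth positive exhaustion function, and $\ddb\rho\le\theta$ by concavity.

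Since $\Ric(\omega)$ is bounded below, $X$ has a smooth exhaustion function with bounded gradient and Laplacian \cite[Chapter I, Theorem 4.2]{SY}. To obtain $\ell$, compose it with a nonnegative function which has small first and second derivatives and increases to infinity slowly enough.
\end{proof}

At the very end we shall need peaks with uniform constants. This is the partial $C^0$ estimate of Donaldson and Sun \cite{DS}, in the form due to Liu and Sz\'ekelyhidi \cite{LS1}.

\begin{prop}[\cite{DS,LS1}]\label{prop peak}
Given $m\ge2$ and $v>0$, there is $q_0$ with the following property. Let $(Y,\eta)$ be a complete K\"ahler manifold of dimension $m$ with $\Ric(\eta)\ge-2\eta$ and $\Vol B(y,1)\ge v$, and let $E$ have curvature $\eta$. Then there is a $(q,\delta)$-peak at $y$ with $q\le q_0$ and $\delta\ge1/q_0$.
\end{prop}

Since this estimate is usually stated for compact manifolds, we recall how it follows from local results. Let $V$ be a tangent cone of a noncollapsed limit of complete K\"ahler manifolds with Ricci curvature bounded below. Write it as a pointed limit of rescaled manifolds $(Y_i,\eta_i,y_i)$ with $\Ric(\eta_i)\ge-o(1)\eta_i$. By \cite{CC}, $V$ is a metric cone; let $r$ be its radial function. As shown in \cite[\S3]{LS2}, using \cite[Theorem 2.1]{LS1} and \cite{CJN}, there is a dilation invariant open set $\mathcal R\subset V$ with two properties:
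\begin{itemize}
\item $V\setminus\mathcal R$ has locally finite $(2m-2)$-dimensional Minkowski content, and hence zero capacity;
\item $\mathcal R$ is covered by charts which are limits of holomorphic charts of $Y_i$, and on the latter $\eta_i$ has potentials converging uniformly to $r^2/2$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop peak}]
Suppose that there is a counterexample for each $q_0=j$. Pass to a pointed limit, and take a tangent cone $V$ at the base point along rescalings $(\eta,E)\mapsto(k_i\eta,E^{k_i})$ by integers $k_i\to\infty$. Then $V$ is the limit of $(Y_i,\eta_i,y_i)$, where $(Y_i,\eta_i,E_i)$ is the $k_i$-rescaling of a counterexample with $j\ge ik_i$. To reach a contradiction, it suffices to find $(q,\delta)$-peaks for infinitely many $E_i$, with $q$ and $\delta$ independent of $i$.

In each chart, $E_i$ has a holomorphic frame whose squared norm converges to $\exp(-r^2/2)$. The transition functions are holomorphic with modulus tending to one. Along a subsequence they converge to locally constant functions, which define a flat unitary line bundle $\mathcal E$ on $\mathcal R$. Away from the vertex, $\mathcal E$ is pulled back from $\mathcal R\cap\{r=1\}$.

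Let $\tau>0$. Choose a Lipschitz function $0\le\chi\le1$ on the link $\{r=1\}$, compactly supported in $\mathcal R$, with $\int(|\nabla\chi|^2+(1-\chi)^2)<\tau$. Write $\chi=\sum\chi_a$, a finite sum subordinate to flat unit frames $\epsilon_a$ whose transition functions take finitely many values. By Dirichlet's theorem, there are $q\ge16$ for which the $q$th powers of all these values are arbitrarily close to one. For such a $q$, the section $s=\sum\chi_a\epsilon_a^q$ satisfies $\int(|\nabla s|^2+(1-|s|)^2)<2\tau$ on the link. Extend $s$ radially, and cut it off near $r=0$ and $r=\infty$. Since $m\ge2$, we obtain a compactly supported Lipschitz section of $\mathcal E^q$ with
\[
\int_V\bigl(q^{-1}|\nabla s|^2+(1-|s|)^2\bigr)\,q^m\exp(-qr^2/2)\le C\tau .
\]
Here and below $C$ is independent of $q$ and $\tau$.

Split $s$ into finitely many pieces supported in small balls inside charts. Their coefficients are strong $W^{1,2}$ limits of Lipschitz functions supported in the corresponding balls of $Y_i$ \cite{AH}. Multiplying these functions by the $q$th powers of the holomorphic frames and summing gives sections $s_i$ of $E_i^q$. Now use the metric $q\eta_i$, and let $d$ be the distance from $y_i$. For large $i$,
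\[
\|\dbar s_i\|^2+\int_{B(y_i,7)}\bigl(|s_i|-\exp(-d^2/4)\bigr)^2\le C\tau .
\]
H\"ormander's estimate on the complete manifold $Y_i$ gives a holomorphic section $\sigma_i$ with $\|\sigma_i-s_i\|^2\le C\tau$. By (E1), (E3) and noncollapsing, $|\sigma_i|$ is $C$-Lipschitz on $B(y_i,5)$. So, for small $\tau$, $|\sigma_i|$ is uniformly close to $\exp(-d^2/4)$ on $B(y_i,4)$. Then $\sigma_i/|\sigma_i(y_i)|$ is a $(q,4/\sqrt q)$-peak for $\eta_i$.
\end{proof}

\subsection{A penalized Dirichlet problem}\label{sec dir}

Let $0<\e\le1$. Our first goal is a complete metric solving
\begin{equation}\label{twist}
\theta_f^m=e^{(1+\e)f+\e\rho}\,\omega^m\quad\text{on }X.
\end{equation}
Put $F=\log(\theta^m/\omega^m)\ge0$ and
\[
C_0=m\log2,\qquad C_1=m\log(\Lambda+1)+1,\qquad C_2=2C_1+2,
\]
\[
f_-=-C_0-\frac{\e\rho}{1+\e},\qquad f_+=C_1-\frac{\e\ell}{1+\e}.
\]
Given $T\ge1$, choose a connected, smoothly bounded domain $\Omega\Subset X$ containing the compact set $\{f_+\ge-T-1\}$. Write $w=f+T$. For $\beta>C_2$, consider
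\begin{equation}\label{dir}
\log\frac{\theta_f^m}{\omega^m}=\mu(b_1,b_2,b_3)\ \text{ on }\overline\Omega,\qquad w=0\ \text{ on }\partial\Omega,
\end{equation}
where
\[
b_1=(1+\e)f+\e\rho,\qquad b_2=w+C_1,\qquad b_3=\beta w+F .
\]
The parameter $\beta$ acts as a penalty, in the spirit of \cite{Be}.

By Guan and Li \cite[Theorem 1.1]{GL}, a Dirichlet problem $\theta_f^m=\psi(x,f)\omega^m$, with $\psi$ smooth and positive, has a solution $f\in C^\infty(\overline\Omega)$ with $\theta_f>0$ provided that it has a smooth subsolution $\underline f$ with $\theta_{\underline f}>0$ and the same boundary values. No pseudoconvexity is required. Since $\mu\le b_3$, the constant $-T$ is such a subsolution. So \eqref{dir} has a solution $f$.

\begin{lemma}\label{lem dir}
If $\beta$ is large enough, depending on $\e$, $T$ and $\Omega$, then:
\begin{enumerate}
\item $\max(f_-,-T)\le f\le\max(f_+,-T)+2$;
\item $|\nabla w|_{\theta_f}\le1$ on $\partial\Omega$;
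\item $\Ric(\theta_f)\ge-2\theta_f$ where $w>C_2/\beta$, and $\Ric(\theta_f)\ge-\beta\theta_f$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The right side of \eqref{dir} is strictly increasing in $f$, so the maximum principle gives $f\ge-T$. Next, $\theta_{f_-}\ge\omega/2$, while $b_1\le-C_0$ when $f=f_-$. So $f_-$ is a subsolution. As $f_-\le f_+<-T$ on $\partial\Omega$, we get $f\ge f_-$. In particular $b_1\ge-2C_0$, and hence
\begin{equation}\label{vol low}
\theta_f^m\ge e^{-2C_0-1}\omega^m .
\end{equation}

Choose a smooth function $\zeta$ vanishing on $(-\infty,-1]$, with $t_+\le\zeta(t)\le t_++1$ and $0\le\zeta',\zeta''\le1$. We claim that
\begin{equation}\label{upper}
w\le W:=\zeta(f_++T)+C_1/\beta .
\end{equation}
Otherwise $w-W$ has a positive interior maximum. Since $\Delta_\omega W\le1$, at that point $\tr_\omega\theta_f\le m\Lambda+1$. By the arithmetic-geometric mean inequality, the left side of \eqref{dir} is then at most $C_1-1$. But at the same point $f>f_+$ and $w>C_1/\beta$, so all three $b_i$ exceed $C_1$, and $\mu\ge C_1-\frac12$. This contradiction proves \eqref{upper}, and (1) follows.

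(2) Let $t$ be the $\omega$-distance to $\partial\Omega$ and let $\tau=\beta^{-1/2}$. For large $\beta$, \eqref{upper} gives $w\le C_1\tau^2$ on the collar $\{t\le\tau\}$. On this collar,
\[
\Delta_\omega w\ge-m\Lambda,\qquad \Delta_\omega(2\tau t-t^2)=-1+O(\tau)\le-\tfrac12 .
\]
Hence $0\le w\le(2m\Lambda+C_1)(2\tau t-t^2)$ there, and $|\nabla w|_\omega=O(\tau)$ on $\partial\Omega$.

On the complex tangent spaces of $\partial\Omega$ we have $\ddb w=(\partial w/\partial t)\,\ddb t=O(\tau)$. So $\theta_f\le2\theta$ on these spaces for large $\beta$. Therefore, on $\partial\Omega$,
\[
|\partial w|^2_{\theta_f}\,\theta_f^m=m\,i\partial w\wedge\dbar w\wedge\theta_f^{m-1}\le m\,i\partial w\wedge\dbar w\wedge(2\theta)^{m-1}=O(\tau^2)\,\omega^m .
\]
Together with \eqref{vol low}, this proves (2).

(3) By concavity of $\mu$, we have $\Ric(\theta_f)\ge-\sum_i\mu_i\,(\theta+\ddb b_i)$. Moreover,
\begin{align*}
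\theta+\ddb b_1&=(1+\e)\theta_f-\e(\theta-\ddb\rho)\le2\theta_f,\\
\theta+\ddb b_2&=\theta_f,\\
\theta+\ddb b_3&=\beta\theta_f-(\beta-1)\theta+\ddb F\le\beta\theta_f .
\end{align*}
The last inequality holds on the compact set $\overline\Omega$ for large $\beta$. If $w>C_2/\beta$, then $b_3\ge b_2+1$, so $\mu_3=0$. This proves (3).
\end{proof}

For each $\e$ and $T$ we fix such $\Omega$ and $\beta$. No constant below depends on these choices.

\subsection{The distance to the boundary}\label{sec dist}

The next proposition is the main estimate. In this subsection, distances, balls and $\Delta$ refer to $(\overline\Omega,\theta_f)$ with its length metric.

\begin{prop}\label{prop dist}
For each $R\ge1$ there is $C_R=C(m,\Lambda,R)$ with the following property. If $o\in X$ and $T\ge C_R(1+\rho(o))$, then $o\in\Omega$, the ball $B(o,R)$ is relatively compact in $\Omega$, and on this ball
\[
\Ric(\theta_f)\ge-2\theta_f,\qquad f\ge-C_R(1+\rho(o)).
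\]
\end{prop}

\begin{proof}
If $T>\rho(o)+C_0+1$, then $o\in\Omega$ and $w(o)>1$. Let $d$ be the distance from $o$, and let $D>0$ be the distance from $o$ to $\{w\le1\}$. The ball $B(o,D)$ is relatively compact in $\Omega$, and $\Ric(\theta_f)\ge-2\theta_f$ on it. We shall use the inequality
\[
\Delta w=\Delta f=m-\tr_{\theta_f}\theta\le m .
\]

\textbf{Step 1.} \emph{If $r\le\min(D,R)$, then $f\ge-C(m,\Lambda,R)(1+\rho(o))$ on $B(o,r/8)$.}

Let $\psi=f+\rho+C_0$. By Lemma \ref{lem dir}(1) and Lemma \ref{lem exh},
\[
(-f-C_0)_+\le\rho/2\le\psi,\qquad\psi(o)\le\rho(o)+C,\qquad\Delta\psi\le m .
\]
By (E2), the average of $\psi$ over $B(o,r/4)$ is at most $C(1+\rho(o))$. Now apply (E1) to $(-f-C_0)_+$, whose Laplacian is at least $-m$.

\textbf{Step 2.} \emph{If $T\ge C'(m,\Lambda,R)(1+\rho(o))$, then $D>R$.}

Suppose that $D\le R$. Set
\[
\kappa=16m+R(4R+C_2)+1,\qquad p(t)=A\bigl(e^{-\kappa t/D}-e^{-2\kappa}\bigr).
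\]
Choose $A=A(m,\Lambda,R)$ so large that
\[
p(D)>1,\qquad\text{and}\qquad p'\le-2,\quad |p'|/D>2m\quad\text{on }[0,2D].
\]
By Step 1, for large $C'$ we have $w\ge A>p(d)$ on $\{d\le D/8\}$. There is a point with $d=D$ and $w=1$. Hence $w-p(d)$ has a negative minimum on $\{d\le2D\}$. It is attained at a point $y$ with $t_0:=d(y)\in(D/8,2D)$, since $p(2D)=0$.

Let $\gamma:[0,t_0]\to\overline\Omega$ be a unit speed shortest path from $o$ to $y$. By the choice of $y$,
\begin{equation}\label{slope}
w(\gamma(t))-w(y)\ge p(t)-p(t_0)\ge2(t_0-t).
\end{equation}
Thus $|\nabla w|(y)\ge2$, and $y\notin\partial\Omega$ by Lemma \ref{lem dir}(2). Also $w(\gamma(t))>0$ for $t<t_0$. So $\gamma$ lies in $\Omega$ and is a geodesic.

Inequality \eqref{slope} also shows that $\gamma$ spends time at most $C_2/(2\beta)$ in the set $\{w\le C_2/\beta\}$. By Lemma \ref{lem dir}(3), the integral along $\gamma$ of the negative part of $\Ric(\gamma',\gamma')$ is therefore at most $4R+C_2$. This bound does not depend on $\beta$.

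For a small vector $V$ at $y$, with parallel extension $V(t)$ along $\gamma$, let $\bar d(\exp_yV)$ be the length of the curve $t\mapsto\exp_{\gamma(t)}(tV(t)/t_0)$. The function $\bar d$ is smooth near $y$, and $\bar d\ge d$ with equality at $y$. The first and second variation formulas give $|\nabla\bar d|(y)=1$ and
\[
2\Delta\bar d(y)=\frac{2m-1}{t_0}-\int_0^{t_0}\frac{t^2}{t_0^2}\Ric(\gamma',\gamma')\,dt\le\frac{\kappa-1}{D}.
\]
Since $p$ is decreasing, $w-p(\bar d)$ has a local minimum at $y$. Hence
\[
2m\ge2\Delta w(y)\ge p''(t_0)-\frac{\kappa-1}{D}|p'(t_0)|=\frac{|p'(t_0)|}{D}>2m,
\]
a contradiction.

The proposition follows by applying Steps 2 and 1 with $8R$ in place of $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm KE}}\label{sec end}

\textbf{Step 1. Interior estimates.} Fix $y\in X$, and take sections $\sigma_0,\dots,\sigma_m$ of $K_X^N$ as in Lemma \ref{lem sec}(2). Let $U$ be a small neighborhood of $y$. In this step, $T$ is large depending on $U$, and the constants are independent of $\e$ and $T$.

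For $x\in U$, Proposition \ref{prop dist} shows that $|\sigma_j|_f\le C$ on the $\theta_f$-ball $B(x,1)$, and that (E3) applies on this ball. So $|\nabla\sigma_j|_f\le C$ on $U$. Since $f\le C_1+2$, we also have $|\sigma_0|_f\ge C^{-1}$ on $U$. Hence the coordinates $\sigma_j/\sigma_0$ have bounded $\theta_f$-gradients. In other words, $\theta_f\ge C^{-1}\omega$ on $U$.

On $U$, the functions $f$ and $b_1$ are bounded, while $b_2,b_3\ge T-C$. Thus \eqref{dir} reduces to \eqref{twist} there, and it follows that $\theta_f\le C\omega$. In particular $f$ is locally bounded in $C^{1,\alpha}$. The complex Evans--Krylov estimate \cite{Wa} and Schauder theory now bound all derivatives of $f$ on compact subsets of $U$.

\textbf{Step 2. The limit $T\to\infty$.} Along a subsequence we obtain a smooth solution $f_\e$ of \eqref{twist} on $X$. The K\"ahler metric $\omega_\e=\theta_{f_\e}$ satisfies $\Ric(\omega_\e)\ge-2\omega_\e$, and
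\begin{equation}\label{two sided}
-C_0-\e\rho\le f_\e\le C_1+2-\e\ell/2 .
\end{equation}
Denote its balls by $B_\e$. A path from $o$ of $\omega_\e$-length less than $R$ has $\theta_f$-length less than $R$ for large $T$ in the subsequence. So Proposition \ref{prop dist} gives
\begin{equation}\label{ball low}
f_\e\ge-C_R(1+\rho(o))\quad\text{on }B_\e(o,R).
\end{equation}
By \eqref{two sided} and \eqref{ball low}, the exhaustion function $\ell$ is bounded on $B_\e(o,R)$. Hence $\omega_\e$ is complete.

\textbf{Step 3. The limit $\e\to0$.} By Step 1, $f_\e\to f_0$ locally smoothly along a sequence $\e\to0$, to which we restrict from now on. The limit $\widetilde\omega=\theta_{f_0}$ is a K\"ahler metric with
\[
\widetilde\omega^m=e^{f_0}\omega^m,\qquad-C_0\le f_0\le C_1+2 .
\]
Thus $\Ric(\widetilde\omega)=-\widetilde\omega$, and the two volume forms are uniformly equivalent.

\textbf{Step 4. Completeness.} Denote the balls of $\widetilde\omega$ by $\widetilde B$, and fix $o\in X$ and $R\ge1$. It suffices to find $\delta>0$ such that $\widetilde B(y,\delta)$ is relatively compact for every $y\in\widetilde B(o,R)$. Indeed, every Cauchy sequence then lies eventually in a compact set. The constants below depend on $o$ and $R$, but not on $y$ or $\e$.

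Given such a $y$, take $\e$ so small that $y\in B_\e(o,R)$. By Step 1, the volume of $B_\e(o,1)$ has a positive lower bound independent of $\e$. By the Bishop--Gromov inequality, so does the volume of $B_\e(y,1)$. Apply Proposition \ref{prop peak} and Lemma \ref{lem sec}(1) to the complete manifold $(X,\omega_\e)$ and the bundle $(K_X,|\cdot|_{f_\e})$. We obtain $\sigma\in H^0(X,K_X^N)$, with $N\le C$, such that $|\sigma(y)|_{f_\e}\ge\frac12$ and $|\sigma|_{f_\e}\le C$ on $X$. By \eqref{two sided} and \eqref{ball low},
\begin{equation}\label{sigma}
|\sigma(y)|\ge C^{-1},\qquad\sup_X|\sigma|\le C,\qquad|\sigma|\to0\ \text{ at infinity}.
\end{equation}

Keep $\sigma$ fixed, and let $x\in\widetilde B(o,R+1)$. For all small $\e'$ we have $B_{\e'}(x,1)\subset B_{\e'}(o,R+2)$. On this ball $|\sigma|_{f_{\e'}}\le C$, by \eqref{ball low} and \eqref{sigma}. Apply (E3) and let $\e'\to0$. It follows that the $\widetilde\omega$-gradient of $|\sigma|_{f_0}$ is at most $C$ on $\widetilde B(o,R+1)$. As $f_0$ is bounded, there is $\delta>0$, independent of $y$, such that $|\sigma|$ has a positive lower bound on $\widetilde B(y,\delta)$. By \eqref{sigma}, this ball is relatively compact. \qed

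\subsection{Proof of Theorem \ref{thm disk}}\label{sec disk}

Now $\omega$ is again the K\"ahler form of $M$. On $X=D(L)$ put $r=|v|_h^2$ and, as in \cite{HCW},
\[
\eta=-\ddb\log(1-r),\qquad\omega_X=\pi^*\omega+\eta .
\]
Locally $r=|\xi|^2H(z)$ and $\omega=\ddb\log H$. Let $G=\det(g_{j\bar k})$. At a given point we may choose the frame so that $dH=0$, and then
\[
\omega_X=\frac{\pi^*\omega}{1-r}+\frac{H\,i\,d\xi\wedge d\bar\xi}{(1-r)^2}.
\]
So $\omega_X$ is a K\"ahler metric with determinant $GH(1-r)^{-n-2}$, a formula which holds in every holomorphic frame. Hence
\begin{equation}\label{ric disk}
-\Ric(\omega_X)=\pi^*(\omega-\Ric(\omega))+(n+2)\eta .
\end{equation}
Since $r$ is plurisubharmonic, $\eta\ge(1-r)^{-2}\,i\partial r\wedge\dbar r\geq 0$. Thus $\pi$ and $\log(1-r)$ are Lipschitz for $\omega_X$, and $\omega_X$ is complete whenever $g$ is. By \eqref{ric disk} and the hypothesis,
\[
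\min(1-\lambda,n+2)\,\omega_X\le-\Ric(\omega_X)\le\max(1+\Lambda,n+2)\,\omega_X .
\]
Now apply Theorem \ref{thm KE} and rescale. \qed

\section{Proof of Theorem \ref{thm counter}}\label{sec counter}

Grauert \cite{Gra} observed that $\bC^2\setminus\{0\}$ carries complete K\"ahler metrics whose potentials are bounded near the origin. We make the Ricci curvature nonpositive by adding a disk which shrinks as one approaches the origin.

First let $n=3$. Let $M=\{(z,w)\in\bC^2\times\bC:z\ne0,\ |w|<1\}$, and put
\[
t=\log|z|^2,\qquad P(t)=e^t+\sum_{j\ge1}j^{-2}\exp(2^{-j}t),\qquad Q=\frac{|z|^4}{1-|w|^2}.
\]
Let $\varphi=P(t)+Q$. Equip $L=M\times\bC$ with the metric $|\xi|^2e^\varphi$, so that $\omega=\ddb\varphi$. The function $\varphi$ is smooth on $M$, satisfies $\varphi\ge|z|^2$, and extends continuously by zero to $\{z=0,\ |w|<1\}$.

\begin{lemma}
The form $\omega$ is a complete K\"ahler metric on $M$ with $\Ric(\omega)\le0$.
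\end{lemma}

\begin{proof}
Write $z=e^\zeta(1,x)$. By unitary invariance it is enough to compute at $x=0$. In the coordinates $(x,\zeta,w)$, the complex Hessian of $\varphi$ there is
\[
\begin{pmatrix}
P'+2Q&0&0\\[2pt]
0&P''+4Q&\dfrac{2Qw}{1-|w|^2}\\[8pt]
0&\dfrac{2Q\bar w}{1-|w|^2}&\dfrac{Q(1+|w|^2)}{(1-|w|^2)^2}
\end{pmatrix}.
\]
It is positive definite. Dividing its determinant by the squared modulus $|z|^4$ of the Jacobian, we find that in the coordinates $(z,w)$
\[
\det(g_{j\bar k})=\frac{(P'+2Q)\bigl((1+|w|^2)P''+4Q\bigr)}{(1-|w|^2)^3}.
\]
The functions $P'$ and $P''$ are sums of positive powers of $|z|$ with positive coefficients. The class of functions with plurisubharmonic logarithm is closed under sums, products and locally uniform limits. It contains the positive powers of $|z|$, as well as $1+|w|^2$ and $(1-|w|^2)^{-1}$. So $\log\det(g_{j\bar k})$ is plurisubharmonic, that is, $\Ric(\omega)\le0$.

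Next, $\omega\ge P''\,i\partial t\wedge\dbar t$. The integral of $\sqrt{P''}$ diverges at $+\infty$. It also diverges at $-\infty$, since its value over $[-2^{j+1},-2^j]$ is at least $1/(ej)$. Thus $t$ is bounded along any curve of finite length. Moreover,
\[
\omega\ge\ddb Q\ge Q\,\ddb\log Q\ge|z|^4\,\frac{i\,dw\wedge d\bar w}{(1-|w|^2)^2}.
\]
So $w$ stays in a compact subset of the unit disk along such a curve. Hence $\omega$ is complete.
\end{proof}

Suppose that $D(L)$ carries a complete K\"ahler--Einstein metric $\widetilde g$. Its Einstein constant is nonpositive, by Myers' theorem. We argue as Mok and Yau do in \cite{MY}. Let $U$ be a small ball in $\bC^4$ about the point $p$ given by $(z,w,\xi)=(0,0,\frac12)$. Then $U'=U\setminus\{z=0\}$ lies in $D(L)$.

The holomorphic functions $\xi z_1,\xi z_2,w,\xi$ are bounded on $D(L)$ and form a coordinate system near $p$. By Yau's Schwarz lemma \cite{Ya}, their $\widetilde g$-gradients are bounded. So $\widetilde g$ dominates a positive multiple of the Euclidean metric on $U'$. On the other hand, $\log\det\widetilde g$ is plurisubharmonic on $U'$. It extends across the codimension two set $\{z=0\}$, and is therefore bounded above near $p$. These two bounds show that $\widetilde g$ is bounded above near $p$. A line segment in $U'$ ending at $p$ then has finite length, contradicting completeness.

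For $n>3$, take the product of $M$ with the unit polydisk in $\bC^{n-3}$, and add $-\sum_j\log(1-|w_j|^2)$ to $\varphi$. The same argument applies, with the additional bounded functions $w_j$. Finally, the metric $\omega_X$ of \S\ref{sec disk} is complete, and $\Ric(\omega_X)\le-\omega_X$ by \eqref{ric disk}. This proves Theorem \ref{thm counter}. \qed

\section{Obstruction flatness and proof of Theorems \ref{thm obs} and \ref{thm compact}}\label{sec obs}

In this section $\nu=n+2$. By \eqref{rec},
\begin{equation}\label{rec2}
\Bigl(1-\frac s\nu\partial_s\Bigr)v_s=\sum_{k=0}^{n+1}a_ks^k=\frac{\omega_s^n}{\omega^n}-a_\nu s^\nu+O(s^{\nu+1}).
\end{equation}

\subsection{Proof of Theorem \ref{thm obs}}

We construct a defining function satisfying \eqref{fef} by a Legendre transform in the fiber. As in the momentum construction (see \cite{HS}), the moment map serves as a coordinate. Here, however, the profile may depend on the base point.

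Work in a chart of $M$ with a frame of $L$ of squared norm $H$, and let $G=\det(g_{j\bar k})$. Use $(z,\log\xi)$ as local coordinates near $S(L)$, and put $t=\log|\xi|^2$. For small $s>0$, define
\[
\Phi(z,s)=\log H+\int_0^s\log\frac{Gv_\sigma}{\nu\sigma^\nu}\,d\sigma .
\]
For fixed $s$ we have $\ddb\Phi=\omega_s$. Denote $s$-derivatives by dots, and relate $s$ to $t$ by $t=s\dot\Phi-\Phi$. Explicitly,
\[
t+\log H=-\nu s+s\log v_s-\int_0^s\log v_\sigma\,d\sigma=-\nu s+O(s^2).
\]
The right side is smooth across $s=0$. So $s=s(z,t)$ is a smooth defining function of $S(L)$, positive on $D(L)$.

Let $\tau=1/s$ and $\Psi(z,\tau)=\tau\Phi(z,1/\tau)$. Then $\Psi_\tau=-t$ and $\Psi_{\tau\tau}=s^3\ddot\Phi$. The Legendre transform $F(z,t)=\Psi+\tau t=\dot\Phi$ satisfies
\[
F_t=\tau,\qquad F_{tt}=-\frac1{\Psi_{\tau\tau}},\qquad F_{j\bar k}-\frac{F_{jt}F_{t\bar k}}{F_{tt}}=\Psi_{j\bar k}.
\]
The determinant of the full complex Hessian of $F$ is therefore
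\[
F_{tt}\det(\Psi_{j\bar k})=-\frac{G}{s^{n+3}\ddot\Phi}\cdot\frac{\omega_s^n}{\omega^n}.
\]
On the other hand, by \eqref{rec2},
\[
e^F\ddot\Phi=\partial_s\frac{Gv_s}{\nu s^\nu}=-\frac{G}{s^{n+3}}\sum_{k=0}^{n+1}a_ks^k .
\]
Let $c=\nu^{(n+1)/\nu}$. The function $u=ce^{-F/\nu}=cs\,(\nu/(Gv_s))^{1/\nu}$ is a smooth defining function, and the last two identities give
\[
J(u)=\frac{\omega_s^n/\omega^n}{\sum_{k\le n+1}a_ks^k}=1+a_{n+2}s^{n+2}+O(s^{n+3}).
\]
Comparison with \eqref{fef} proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm compact}}

We deform the K\"ahler class, as LeBrun and Simanca \cite{LeS} did for extremal metrics. The linearized operator is a polynomial in the Laplacian. A corresponding factorization on Sasakian $\eta$-Einstein manifolds is due to Takeuchi \cite{Ta}; we derive the form we need from \eqref{rec}.

\begin{lemma}\label{lem lin}
If $\Ric(\omega)=\omega$, then the derivative of $a_{n+2}$ at $\omega$ in the direction $\ddb\psi$ is
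\[
\delta a_{n+2}=c_n\prod_{l=-1}^{n+1}\bigl(l(n-l)-(n+1)\Delta\bigr)\psi,\qquad c_n\ne0 .
\]
\end{lemma}

\begin{proof}
Here $\omega_s=(1-s)\omega$, and \eqref{rec2} gives
\[
v_s=(1-s)^{n+1}\Bigl(1+\frac s{n+1}\Bigr)+O(s^\nu).
\]
The variation of $\omega_s$ is $\ddb y$, where $y=\psi+\int_0^s\delta\log(Gv_\sigma)\,d\sigma$. Hence
\[
\delta(v_s\omega^n)=v_s\dot y\,\omega^n,\qquad\delta(\omega_s^n)=(1-s)^{n-1}\Delta y\,\omega^n .
\]
Multiply \eqref{rec2} by $\omega^n$, linearize, and divide by $(1-s)^{n-1}\omega^n$. This yields
\begin{equation}\label{ode}
\frac s\nu(1-s)^2\Bigl(1+\frac s{n+1}\Bigr)\ddot y-(1-s)\dot y+\Delta y=\delta a_\nu\,s^\nu+O(s^{\nu+1}),\qquad y|_{s=0}=\psi .
\end{equation}
Comparing coefficients shows that $\delta a_\nu$ is a polynomial in $\Delta$, depending only on $n$, applied to $\psi$. To find this polynomial, replace $\Delta$ by the number $-j(j+n)/(n+1)$, and substitute
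\[
x=\frac{\nu s}{n+1+s},\qquad y=\Bigl(1+\frac s{n+1}\Bigr)(1-x)^jZ(x).
\]
The left side of \eqref{ode} becomes $(n+1+s)(n+1)^{-2}(1-x)^{j+1}$ times
\[
x(1-x)Z''-\bigl(\nu+(2j-1)x\bigr)Z'-(j-1)^2Z .
\]
If $Z=\sum Z_kx^k$, the coefficient of $x^k$ in this expression is
\[
(k+1)(k-\nu)Z_{k+1}-(k+j-1)^2Z_k .
\]
It vanishes for $k<\nu$, and for $k=\nu$ it is a nonzero constant multiple of $\delta a_\nu$. So $\delta a_\nu$ is a nonzero multiple, depending only on $n$, of
\[
\prod_{l=-1}^{n+1}(j+l)^2\,\psi=\prod_{l=-1}^{n+1}(j+l)(j+n-l)\,\psi=\prod_{l=-1}^{n+1}\bigl(j(j+n)+l(n-l)\bigr)\psi .\qedhere
\]
\end{proof}

Let $Y$ be as in Theorem \ref{thm compact}(1), and let $M=Y\times\mathbb{CP}^k$ with $k\ge0$ and $n=\dim M$. Let $\omega_0$ be the product of $\omega_Y$ with the Fubini--Study metric, normalized so that $\Ric(\omega_0)=\omega_0$. Fix $0<\gamma<1$. For a small harmonic real $(1,1)$-form $\alpha$ on $Y$, and a small $\psi\in C^{2n+6,\gamma}(Y)$ of mean zero, put
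\[
\omega=\omega_0+\alpha+\ddb\psi,\qquad\mathcal A(\alpha,\psi)=a_{n+2}(\omega)\,\omega^n/\omega_0^n .
\]
By \eqref{rec}, $\mathcal A$ has order at most $2n+6$ in $\psi$. By homogeneity of $\mathbb{CP}^k$, it is a function on $Y$. It has mean zero, because $\int_M\omega_s^n=([\omega]-s[\Ric(\omega)])^n$ has degree at most $n$ in $s$. So $\mathcal A$ is a smooth map into the functions of mean zero in $C^{0,\gamma}(Y)$.

Its derivative in $\psi$ at $(0,0)$ is the elliptic operator of order $2n+6$ in Lemma \ref{lem lin}. The factors with $0\le l\le n$ are invertible on functions of mean zero. The remaining two are multiples of $\Delta+1$. On $Y$, a function in the kernel of $\Delta+1$ has holomorphic $(1,0)$-gradient, by the Lichnerowicz--Matsushima theorem, and so it vanishes. The derivative is therefore an isomorphism. The implicit function theorem gives $\psi(\alpha)$, depending smoothly on small $\alpha$, with $\psi(0)=0$ and $\mathcal A(\alpha,\psi(\alpha))=0$. By elliptic regularity, $\psi(\alpha)$ is smooth. The case $k=0$ proves (1).

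For (2), let $Y$ be a smooth cubic surface and $k=n-2$. Then $Y$ has a K\"ahler--Einstein metric \cite{Ti} and no nonzero holomorphic vector fields. Moreover, $H^2(Y,\mathbb R)=H^{1,1}(Y,\mathbb R)$ has dimension seven. The real $(1,1)$-forms at a point form a space of dimension four, so some nonzero harmonic form vanishes at a point. The harmonic forms with constant eigenvalues relative to $\omega_Y$ thus form a proper closed subset of the space of harmonic forms. Choose $\alpha$ outside this subset, with $[\alpha]\in2\pi H^2(Y,\mathbb Q)$, and put
\[
\eta_t=\omega_Y+t\alpha+\ddb\psi(t\alpha).
\]

Suppose that $\eta_t$ has constant Ricci eigenvalues for a sequence of nonzero $t\to0$. Then
\[
\alpha'=\lim_{t\to0}\frac{\eta_t-\Ric(\eta_t)}t
\]
has constant eigenvalues relative to $\omega_Y$. It is closed and has constant trace, so it is harmonic. It is also cohomologous to $\alpha$. Hence $\alpha'=\alpha$, contrary to the choice of $\alpha$.

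For small rational $t\ne0$, the product of $\eta_t$ with the Fubini--Study metric is therefore obstruction flat and has nonconstant Ricci eigenvalues. Its class lies in $2\pi H^2(M,\mathbb Q)$, so a positive multiple of it is the curvature of a Hermitian line bundle $L^*$. By \eqref{rec}, $a_j(c\omega)=c^{-j}a_j(\omega)$ for constants $c>0$. Hence $S(L)$ is obstruction flat, by Theorem \ref{thm obs}. \qed

\end{document}
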